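\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\se}{\mathsf e}
\newcommand{\sff}{\mathsf f}
\newcommand{\lle}{\preccurlyeq}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\title{Conjugacy classes and cohomology of principal arithmetic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the multiplicity bound of Sarnak and Xue uniformly over all cocompact principal arithmetic lattices of classical type. The number field, the form of the group, the parahoric subgroups and the weights at the compact places may all vary, and the only loss is a factor exponential in the degree of the field. This gives power savings for the Betti numbers of families of pairwise incommensurable locally symmetric spaces. The main new tool is a bound for orbital integrals of parahoric subgroups that allows singular elements and is uniform in the local field.
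\end{abstract}

\maketitle

\section{Introduction}

Fix a semisimple Lie group $G_\infty$ without compact factors, and a Haar measure on it. If $\Gamma\subset G_\infty$ is a cocompact lattice and $\pi$ is an irreducible unitary representation, let $V(\Gamma)$ be the covolume of $\Gamma$, and $m(\pi,\Gamma)$ the multiplicity of $\pi$ in $L^2(\Gamma\backslash G_\infty)$. Let $p(\pi)$ be the infimum of the $p\ge2$ for which the $K_\infty$-finite matrix coefficients of $\pi$ lie in $L^p$, where $K_\infty$ is a maximal compact subgroup. Sarnak and Xue \cite{SX} conjectured that
\begin{equation}\label{SX}
m(\pi,\Gamma)\ll_{\pi,\epsilon}V(\Gamma)^{2/p(\pi)+\epsilon}
\end{equation}
as $\Gamma$ runs over the principal congruence subgroups of a fixed arithmetic lattice. By Matsushima's formula, such a bound controls the growth of cohomology. This article is about whether (\ref{SX}) persists when the commensurability class of $\Gamma$ varies.

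Within one commensurability class there are two main lines of work. The endoscopic classification gives strong bounds for cohomological representations of unitary groups; see Marshall \cite{Ma2} for $U(4)$, Marshall--Shin \cite{MS}, and Dalal--Gerbelli-Gauthier \cite{DG}. The Kuznetsov formula gives density theorems for congruence subgroups of $SL_n(\Z)$ \cite{Bl,As,ABN}. The relation between (\ref{SX}) and lattice point counting is developed in \cite{GK,Lu}.

Much less is known for families that cross commensurability classes, which are called horizontal. Fr\k{a}czyk, Harcos, Maga and Mili\'cevi\'c \cite{FHMM} proved a strong form of (\ref{SX}) for spherical representations of $SL_2(\R)^a\times SL_2(\C)^b$, over fields of fixed degree. For general $G_\infty$, Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} showed that Betti numbers of congruence lattices outside the middle degree are $o(V(\Gamma))$. For fields of bounded degree their argument gives no rate, because it avoids estimating the singular terms of the trace formula. We estimate these terms for the classical groups, accurately enough to reach the exponent in (\ref{SX}).

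Let $F$ be a number field of degree $d$. Let $G$ be an anisotropic, simply connected, absolutely almost simple $F$-group with $G(F\otimes\R)=G_\infty\times G_c$, where $G_c$ is compact. Let $K=\prod K_v$ be a compact open subgroup of $G(\A_f)$ in which every $K_v$ is parahoric. Then $\Gamma=G(F)\cap K$ is a cocompact lattice in $G_\infty$, called a \emph{principal arithmetic lattice}. Every irreducible cocompact arithmetic lattice is commensurable with one of these, and the maximal ones are among their normalizers \cite{BP}. We say that $\Gamma$ has \emph{classical type} if $G$ has type $A$, $B$, $C$ or $D$ and is not a triality form.

\begin{theorem}\label{simple}
Let $\pi$ be a nontempered irreducible unitary representation of $G_\infty$, and let $\epsilon>0$. There is $C=C(G_\infty,\pi,\epsilon)$ such that every cocompact principal arithmetic lattice $\Gamma\subset G_\infty$ of classical type satisfies
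\[
m(\pi,\Gamma)\le C^d\,V(\Gamma)^{2/p(\pi)+\epsilon}.
\]
\end{theorem}

Thus (\ref{SX}) holds for all such lattices over fields of bounded degree, and along every sequence with $V(\Gamma)^{1/d}\to\infty$. Theorem \ref{main} is a more general statement, which is also uniform in a weight at the compact places.

Let $p_i$ be the minimum of $p(\pi)$ over the irreducible unitary $\pi$ with $H^i(\g_\infty,K_\infty;\pi)\ne0$. By \cite[Ch.~III]{BW}, we have $p_i>2$ whenever $|2i-\dim G_\infty/K_\infty|>\operatorname{rank}G_\infty-\operatorname{rank}K_\infty$.

\begin{cor}\label{betti}
Suppose that $p_i>2$, and let $\Gamma$ be as in Theorem \ref{simple}. There is $C=C(G_\infty,\epsilon)$ such that the following hold.
\begin{enumerate}[(a)]
\item We have $\dim H^i(\Gamma,\C)\le C^dV(\Gamma)^{2/p_i+\epsilon}$.
\item Suppose that $F\neq\Q$ is totally real, and $G$ is noncompact at only one infinite place. Then for every irreducible finite dimensional representation $W$ of $G_\infty$, we have $\dim H^i(\Gamma,W)\le C^d(V(\Gamma)\dim W)^{2/p_i+\epsilon}$.
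\end{enumerate}
\end{cor}

For real hyperbolic $n$-space and $i<(n-1)/2$, the exponent is $2i/(n-1)$. For complex hyperbolic $n$-space and $i<n$, it is $i/n$. For $SU(2,2)$ it is $1/2$ in degree 2 and $2/3$ in degree 3. None of these results depends on the endoscopic classification.

\subsection{Outline of proof}

As in \cite{SX,FHMM}, we apply the trace formula to a positive definite function $h*h^*$, where the support of $h$ has volume about $V(\Gamma)$. We must show that the whole geometric side is essentially no larger than the identity term. We group the terms by geometric conjugacy class, in the manner of Frenkel, Langlands and Ng\^o \cite{FLN}, and proceed in three steps.

\medskip\noindent
{\bf Step 1:} Bound the contribution of one class in terms of its centralizer $M$.

\noindent
{\bf Step 2:} Count the classes with centralizer $M$ that meet the support.

\noindent
{\bf Step 3:} Check that the saving in Step 1 pays for the count in Step 2.
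\medskip

The difficulty in Step 1 is at the finite places. The general uniform bounds for orbital integrals, in \cite{ST} and its appendices, lose a power of the order of the residue field, and we cannot afford this. We need a bound whose exponent, for regular elements, is the one suggested by the dimension formula for affine Springer fibers \cite{KL,Be,Ts}, and whose constant is absolute.

We regard a conjugacy class as a twisted form of a fiber of the parabolic Grothendieck--Springer space, which is smooth over $\Z$. Its volume may then be bounded by a degree, as in Oesterl\'e's work \cite{Oe}. The volume form is the square root of the determinant of a bilinear form, whose alternating part is the two-form of \cite{AMM,Bo}. The parahoric condition forces this bilinear form to degenerate modulo the maximal ideal of a ramified extension. Because the form is defined over the ground field, it degenerates modulo a uniformizer of the ground field, and this gives the full saving.

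In Step 2 we count integral characteristic polynomials with prescribed multiplicities of roots. Step 3 is an inequality between dimensions of conjugacy classes in complex classical groups.

Our results have several limitations. We do not treat nonuniform lattices, exceptional or triality types, or levels deeper than parahoric. We bound one representation at a time, whereas \cite{FHMM} sum over sets of spherical representations. For a maximal lattice, we obtain a bound in terms of the covolume of the principal lattice that it normalizes. Finally, if $V(\Gamma)^{1/d}$ stays bounded, as it can in a class field tower, then $C^d$ is a power of the volume and we do not obtain (\ref{SX}).

\section{Number fields, groups and measures}

A quantity is called \emph{bounded} if it is bounded in terms of the Dynkin type of $G$. The letter $C$ and all implied constants may depend on $G_\infty$, $\pi$ and $\epsilon$, but not on $F$, $G$, $K$ or the weight.

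\subsection{Number fields}

We write $\Delta_F$ for the absolute discriminant of $F$, and $q_v$ for the order of the residue field at $v$. At most $dy$ places have $q_v\le y$. It follows that for any constant $C_0$ and any finite set $\Sigma$ of finite places,
\begin{equation}\label{divisor}
C_0^{|\Sigma|}\le C^d\prod_{v\in\Sigma}q_v^\epsilon .
\end{equation}

A \emph{box} is a set of conditions $|\sigma y|\le X_\sigma$, one for each complex embedding $\sigma$, with $X_\sigma=X_{\bar\sigma}\ge1$. Its \emph{size} is $X=\prod X_\sigma$.

\begin{lemma}\label{box}
A box of size $X$ contains at most $C^dX$ elements of $\cO_F$. If $X\ge C_0^{-d}\Delta_F$ for a constant $C_0$, it contains at most $C^dX\Delta_F^{-1/2}$. The first bound also holds for the integers of trace zero in a quadratic extension of $F$, with $\sigma$ still running over the embeddings of $F$.
\end{lemma}

\begin{proof}
For the first and last claims, cut the box into at most $C^dX$ pieces, in each of which all differences have norm less than 1. For the second, enlarge the box so that $X\ge\Delta_F$. Majorize it by a product of nonnegative functions, one at each infinite place, with total integral at most $C^dX$ and Fourier transform supported where $|\sigma y|<1/X_\sigma$. This region contains no nonzero element of the inverse different, so Poisson summation gives the claim.
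\end{proof}

\begin{lemma}\label{Lvalue}
Let $F'/F$ be Galois of bounded degree. Let $X$ be a rational representation of its Galois group, of bounded dimension and with no invariants. Then $L(1,X)\le C^d\Delta_{F'}^\epsilon$.
\end{lemma}

\begin{proof}
Put $\mathcal L=d+\log\Delta_{F'}$. By Stark \cite{St}, $\zeta_{F'}$ has at most one zero within $1/4\mathcal L$ of $1$, any such zero is simple, and $L(s,X)$ is holomorphic there. Use Brauer induction to write $L(s,X)$ as a product of Hecke $L$-functions with bounded exponents. Their Hadamard products give
\[
\frac{L'}{L}(s,X)=\sum_z\operatorname{ord}_z L(\cdot,X)\operatorname{Re}\frac1{s-z}+O(\mathcal L),\qquad 1\le s\le1+1/\mathcal L .
\]
Here $z$ runs over the distinct nontrivial zeros of $\zeta_{F'}$, and $|\operatorname{ord}_zL|\ll\operatorname{ord}_z\zeta_{F'}$. The exceptional zero makes a nonnegative contribution. The others contribute $O(\mathcal L)$, by comparison with the same sum for $\zeta_{F'}$ at $1+1/\mathcal L$. Hence
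\[
L(1,X)\ll L(1+1/\mathcal L,X)\le\zeta_F(1+1/\mathcal L)^{\dim X}.
\]
The completed zeta function times $s(s-1)$ is increasing for $s\ge1$. Comparing with $s=1+\epsilon$ gives $\zeta_F(1+1/\mathcal L)\le C^d\mathcal L\Delta_F^\epsilon$, and the lemma follows.
\end{proof}

\subsection{Algebraic groups}\label{groups}

Let $\cG$ be the split simply connected group over $\Z$ of the same type as $G$. Let $\g$ be its Lie algebra, $B$ the Killing form, $T$ a split maximal torus, and $r$ the rank. Let $n$ be the dimension of the standard representation. We take $r\ge2$ in types $B$ and $C$, and $r\ge4$ in type $D$.

Fix an isomorphism $G\simeq\cG$ over $\overline F$. In type $D_4$, we choose it so that the Galois group fixes the standard representation, and we only consider automorphisms of $\cG$ that fix this representation. All local identifications of $G$ with $\cG$ will differ from this one by inner automorphisms. If $G$ is an outer form, $L/F$ denotes the quadratic extension over which it becomes inner, and $\mathfrak d$ the norm of the relative discriminant. We let $r_0$ be the number of orbits of the involution of the Dynkin diagram, and put $r_0=r$ if there is no such involution.

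Let $P=MN$ be a proper standard parabolic subgroup of $\cG$, and let $Z_M$ be the connected center of $M$. Put
\[
k=\dim Z_M,\qquad j=r-k .
\]
In type $A$, the group $M$ has blocks $m_1,\dots,m_{k+1}$. In the other types, it is isogenous to the product of $GL(m_1)\times\dots\times GL(m_k)$ with a classical group on $m_0$ variables, where $m_0\neq2$ in type $D$. We attach two numbers to $M$, which will be the exponents in our count of conjugacy classes.
\begin{itemize}
\item If $M=T$, then $\kappa=1$ and $\varsigma=(r-r_0)/2$.
\item If $M\ne T$ in type $A$, then $\varsigma=\lfloor k/2\rfloor/2$. We put $\kappa=k/r$ if $k\ge2$, and $\kappa=2/(n\max(m_1,m_2))$ if $k=1$. In both cases $\kappa\le k/r$.
\item If $M\neq T$ in the other types, then $\varsigma=0$. We put $\kappa=2k/(2r-1)$ in type $D$ with $m_0>0$, and $\kappa=k/r$ otherwise.
\end{itemize}

The parabolic Grothendieck--Springer space is $\cY=\cG\times^P(Z_MN)$. It has a smooth map $\zeta:\cY\to Z_M$, with fibers $\cY_z$ of dimension $\dim\cG/M$. It also has a proper map $\mu:\cY\to\cG$, given by $\mu(x,g)=xgx^{-1}$. If $z$ is a point of $Z_M$ over a field and its centralizer is $M$, then $\mu$ identifies $\cY_z$ with the conjugacy class of $z$.

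Let $\theta$ be an automorphism of $\cG_\C$ of finite order. The group $H=\cG^\theta$ is connected and reductive, by Steinberg's theorem. Writing $g^H$ for the $H$-conjugacy class of $g$, we define
\[
b(\theta)=\tfrac12\dim\cG/H,\qquad
s(M,\theta)=\tfrac12\Big(\dim\cG/M-\max_{g\in H\cap\mu(\cY)}\dim g^H\Big).
\]
Step 3 is the following proposition, which we prove in Section \ref{ineq}.

\begin{prop}\label{dimineq}
\begin{enumerate}[(a)]
\item We have $s(M,\theta)\ge\kappa b(\theta)$ if $\theta$ is inner, and $s(M,\theta)\ge\kappa b(\theta)-\varsigma$ if $\theta$ is outer.
\item If $M\ne T$, then $\kappa\dim\cG\le\dim\cG/M$.
\end{enumerate}
\end{prop}

\subsection{Parahoric subgroups}\label{parahoric}

We recall some facts from Bruhat--Tits theory; see \cite[\S4]{RY} for the tame case. The group $K_v$ is the stabilizer of a point of the building whose coordinates have bounded denominators. This point becomes hyperspecial over a splitting field $E/F_v$ of bounded degree. We may therefore identify $G_E$ with $\cG_E$ so that $K_v\subset\cG(\cO_E)$.

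Let $p_0$ be a sufficiently large bounded number, and call $v$ \emph{large} if its residue characteristic exceeds $p_0$. For large $v$, the extension $E/F_v$ is tame. A generator of inertia acts on the special fiber of $\cG$ by an automorphism of bounded order. After conjugation, this is the reduction of an automorphism $\theta_v$ from a fixed finite list defined over a cyclotomic ring. It has the following properties.
\begin{itemize}
\item The reduction of $K_v$ lies in $\cG^{\theta_v}$, and the reductive quotient of $K_v$ has the same dimension as $\cG^{\theta_v}$.
\item $\theta_v$ is trivial exactly when $K_v$ is hyperspecial.
\item $\theta_v$ is outer exactly when $G$ is an outer form and $L/F$ ramifies at $v$.
\end{itemize}
Let $R$ be the set of large $v$ with $\theta_v\ne1$, and $R'\subset R$ the set where $\theta_v$ is outer. The product of the $q_v$ over the places that are not large is at most $C^d$. For outer forms we have $\prod_{R'}q_v\le\mathfrak d\le C^d\prod_{R'}q_v$.

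\subsection{Measures on conjugacy classes}

Let $\cC$ be a conjugacy class, let $g\in\cC$, and write $A=\Ad g$. Right translation identifies $T_g\cC$ with $(1-A)\g$. We define an invariant bilinear form on $\cC$ by
\[
\beta((1-A)X,(1-A)X')=B((1-A)X,X').
\]
If $\cC$ is a semisimple geometric class in $G$ that meets $G(F)$, then $\beta$ is nondegenerate and defined over $F$. We let $\ell_v$ be the measure $|\det\beta|_v^{1/2}$ on $\cC(F_v)$, where $\cO_v$ has volume 1 for finite $v$. This is $|D(g)|_v^{1/2}$ times the quotient measure defined by $B$, where $D(g)=\det(1-A\mid\g/\g_g)$. As $\det\beta$ is an $F^\times$-multiple of the square of an invariant volume form, the $\ell_v$ may be used to compute Tamagawa measures.

\section{Application of the trace formula}

In this section we state the general form of Theorem \ref{simple}, and reduce it to the three steps described above.

\subsection{Notation}

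Let $\xi$ be an irreducible representation of $G_c$, with character $\chi_\xi$. Let $m(\pi,\xi,\Gamma)$ be the multiplicity of $\pi\otimes\xi$ in $L^2(\Gamma\backslash G_\infty\times G_c)$. We put
\[
Q=\Delta_F^{\dim\cG/2}\prod_{v\in R}q_v^{b(\theta_v)}\cdot\dim\xi ,
\]
and write $X\lle Y$ if $X\le C^dQ^\epsilon Y$ for every $\epsilon>0$. Prasad's volume formula \cite{Pr} expresses $V(\Gamma)$ as $\Delta_F^{\dim\cG/2}$ times a product of local factors, in which we include the contribution of $\mathfrak d$. At $v\in R$, the factor is $q_v^{b(\theta_v)}$ up to a bounded multiple. At the other large places it is $1+O(q_v^{-2})$. The remaining factors have product between $C^{-d}$ and $C^d$. By (\ref{divisor}),
\begin{equation}\label{volume}
V(\Gamma)\dim\xi\lle Q\lle V(\Gamma)\dim\xi .
\end{equation}

An element of $G(F)$ is \emph{neat} if its eigenvalues in a faithful representation generate a torsion-free group. Take a faithful $F$-representation of bounded dimension, a place $v\mid3$, and a $K_v$-stable lattice. The elements of $\Gamma$ that act trivially on this lattice modulo 3 are neat, and they form a normal subgroup $\Gamma'$ of index at most $C^d$.

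Every element of $G(F)$ is semisimple, as $G$ is anisotropic. If $\gamma\ne1$ is neat, then $\gamma$ is conjugate over $\overline F$ to an element of some $Z_M$ whose centralizer is exactly $M$. We then say that its geometric class has \emph{type} $M$.

Let $\rho$ be the half sum of the positive restricted roots of $G_\infty$, and let $\Xi$ be Harish-Chandra's spherical function. Fix a compact, symmetric, bi-$K_\infty$-invariant neighbourhood $\Omega$ of 1, depending at most on $\pi$. We consider continuous functions $f$ on $G_\infty$ for which
\begin{equation}\label{test}
|f|\le\Xi,\qquad\operatorname{supp}f\subset\Omega a\Omega a^{-1}\Omega,\qquad Q\le e^{2\rho(\log a)}\ll Q,
\end{equation}
for some $a$ in the closed positive chamber. For a neat geometric class $\cC$ that meets $\Gamma$, we put
\[
J_\cC(f)=\frac{|\chi_\xi(\cC)|}{V(\Gamma)}\int_{\Gamma\backslash G_\infty}\sum_{\gamma\in\Gamma\cap\cC}|f(x^{-1}\gamma x)|\,dx .
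\]

\subsection{Reduction of Theorem \ref{simple} to conjugacy classes}

Theorem \ref{simple} is the case $\xi=1$ of the following result.

\begin{theorem}\label{main}
If $\pi$ is nontempered and $\Gamma$ is a cocompact principal arithmetic lattice of classical type, then
\[
m(\pi,\xi,\Gamma)\le C^d(V(\Gamma)\dim\xi)^{2/p(\pi)+\epsilon}.
\]
\end{theorem}

Steps 1 and 2 are the next two propositions, which are proved in Sections \ref{single} and \ref{summing}. In both, $f$ satisfies (\ref{test}).

\begin{prop}\label{oneclass}
If $\cC$ has type $M$, then
\[
J_\cC(f)\lle\Delta_F^{-\dim(\cG/M)/2}\prod_{v\in R}q_v^{-s(M,\theta_v)}\cdot(\dim\xi)^{1-\kappa}.
\]
\end{prop}

\begin{prop}\label{count}
The number of classes of type $M$ with $J_\cC(f)\ne0$ is $\lle Q^\kappa\prod_{v\in R'}q_v^{-\varsigma}$. If $M=T$, this bound may be multiplied by $\Delta_F^{-r/2}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
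Multiply the bounds in the two propositions. By Proposition \ref{dimineq}, the exponents of $\Delta_F$ and of each $q_v$ in the product are at most zero. The identity class contributes at most $\dim\xi$. Therefore
\begin{equation}\label{geom}
\sum_{\cC\text{ neat}}J_\cC(f)\lle\dim\xi .
\end{equation}

Write $\pi$ as a Langlands quotient induced from a parabolic with split component $\mathfrak a'$, and let $\nu$ be the real part of its exponent. We use two standard facts \cite[Chs.~VII--VIII]{Kn}. First, the $K_\infty$-finite coefficients of $\pi$ are $\ll e^{(\nu-\rho)(Y)}(1+|Y|)^C$ for $Y$ in the positive chamber. This implies that $\sup\nu(Y)/\rho(Y)\ge1-2/p(\pi)$. Second, there are $K_\infty$-finite vectors $u,u'$ such that, for each $Y$ in the open chamber of $\mathfrak a'$ and all large $t$,
\[
|\langle\pi(\exp tY)u,u'\rangle|\gg e^{t(\nu-\rho)(Y)} .
\]
Projecting a dominant $Y$ to $\mathfrak a'$ keeps it dominant, preserves $\nu(Y)$, and does not increase $\rho(Y)$. We may therefore fix $Y$ in the open chamber of $\mathfrak a'$ with $\nu(Y)\ge(1-2/p(\pi)-\epsilon)\rho(Y)$. This gives $a=\exp tY$, of the size required in (\ref{test}), with
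\[
|\langle\pi(a)u,u'\rangle|^2\gg Q^{-2/p(\pi)-\epsilon}.
\]

Fix $\varphi\in C_c^\infty(G_\infty)$ such that $\pi(\varphi)$ fixes $u$ and $u'$, and let $h=\varphi^**\delta_a*\varphi$. For suitable $\Omega$ we have $|h|\ll Q^{-1}1_{\Omega a\Omega}$, and $\Omega a\Omega$ has volume $\ll Q$. The bound for $K_\infty$-invariant coefficients of the regular representation \cite{CHH} gives $|h*h^*|\ll Q^{-1}\Xi$. Thus a constant multiple of $Q\,h*h^*$ satisfies (\ref{test}).

Apply the trace formula for $\Gamma'$ to $(h*h^*)\otimes\overline{\chi_\xi}$. Every spectral term is nonnegative, and $\tr\pi(h*h^*)\gg Q^{-2/p(\pi)-\epsilon}$. By (\ref{geom}),
\[
m(\pi,\xi,\Gamma)\le m(\pi,\xi,\Gamma')\lle Q^{2/p(\pi)}\cdot Q^{-1}[\Gamma:\Gamma']V(\Gamma)\dim\xi .
\]
The theorem now follows from (\ref{volume}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{betti}]
Matsushima's formula expresses $\dim H^i(\Gamma,\xi^\vee)$ as a fixed linear combination of the $m(\pi,\xi,\Gamma)$. Here $\pi$ runs over the finitely many irreducible unitary representations with $H^i(\g_\infty,K_\infty;\pi)\ne0$. This gives (a).

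For (b), we use Galois conjugation of weights, as in \cite{Ma1}. Choose an automorphism of $\C$ that carries the noncompact embedding of $F$ to a compact one. It preserves the dimension of group cohomology, and turns $W|_\Gamma$ into the restriction of an irreducible representation of $G_c$ of the same dimension. The bound for this representation follows as in (a).
\end{proof}

\section{Controlling a single class}\label{single}

We now prove Proposition \ref{oneclass}. Fix a class $\cC$ of type $M$, and let $m=\dim\cC$.

\subsection{The finite places}

The main local result is the following.

\begin{prop}\label{local}
There is a bounded $C$ such that $\ell_v(\cC(F_v)\cap K_v)\le C$ for every finite $v$, and
\[
\ell_v(\cC(F_v)\cap K_v)\le Cq_v^{-s(M,\theta_v)}\qquad\text{for }v\in R .
\]
\end{prop}

We begin by extending $\beta$ to $\cY$. A tangent vector to $\cY_z$ at $(x,g)$ is represented by a pair $(X,U)\in\g\oplus\n$, corresponding to the curve $(xe^{tX},e^{tU}g)$. Put $A=\Ad g$. The pairs $(X,-(1-A)X)$ with $X\in\operatorname{Lie}P$ represent zero. Up to conjugation by $x$, we have $d\mu(X,U)=(1-A)X+U$. Define
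\begin{equation}\label{beta}
\beta((X,U),(X',U'))=B((1-A)X+U,X')-B(AX,U').
\end{equation}
As $\operatorname{Lie}P$ is orthogonal to $\n$, this vanishes if either pair represents zero. It is therefore a bilinear form, defined over $\Z$, on the relative tangent bundle of $\zeta$.

If $z$ has centralizer $M$, we may write $U'=(1-A)X''$ with $X''\in\n$. Then $-B(AX,U')=B((1-A)X+U,X'')$. It follows that on $\cY_z$, the form (\ref{beta}) is the pullback of the form $\beta$ on the class of $z$.

\begin{lemma}\label{rank}
Work over $\C$. Let $z\in Z_M$ be arbitrary, and let $S\subset\cY_z$ be an irreducible subvariety that $\mu$ maps into a single conjugacy class $\cC'$. At a general point of $S$, the restriction of $\beta$ to $TS$ has rank at most $\dim\mu(S)$.
\end{lemma}

\begin{proof}
We claim that if $U=(1-A)X$ and $U'$ are tangent, at a general point $g$, to an irreducible subvariety of $\cC'\cap zN$, then $B(X,U')=0$.

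Grant this, and lift $S$ to $\cG\times zN$. The second projection of the lift lands in $\cC'\cap zN$. If $(X,U)$ is tangent to $S$ and is killed by $d\mu$, then $U=-(1-A)X$. For any $(X',U')$ tangent to $S$, the form (\ref{beta}) is then $-B(X+U,U')=0$. Thus the kernel of $d\mu$ lies in the left kernel of $\beta|_{TS}$, which proves the lemma.

To prove the claim, let $N_0$ be the unipotent radical of the standard Borel subgroup. Every element of $zN_0$ is $N_0$-conjugate to $z\exp e$ for some $e\in\n_0\cap\g_z$, and there are finitely many nilpotent orbits in $\g_z$. By generic smoothness and bilinearity, we may assume that $g=z\exp e$, and that each of $U=(1-A)X$ and $U'=(1-A)X'$ is of one of two kinds:
\begin{enumerate}[(i)]
\item $X\in\n_0$;
\item $X\in\g_z$, and $[X,e]$ is tangent at a general point to a fixed subvariety of the intersection of $\n_0$ with a nilpotent orbit of $\g_z$.
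\end{enumerate}
If $X\in\n_0$, then $B(X,U')=0$. If $X'\in\n_0$, then $B(X,U')=-B(A^{-1}U,X')=0$. If both are of the second kind, then $U'=[X',e]+[e,U'']$ with $U''\in\n_0$. We have $B(X,[e,U''])=B([X,e],U'')=0$. The remaining term $B(X,[X',e])$ is the Kirillov form. It vanishes because the intersection of a nilpotent orbit with the nilradical of a Borel subalgebra is isotropic, as are all its subvarieties \cite[Theorem 3.3.7 and \S1.3]{CG}.
\end{proof}

\begin{lemma}\label{strata}
Let $H=\cG^\theta$ and $s=s(M,\theta)$. Over $\overline\Q$, the variety $\mu^{-1}(H)$ is a finite union of locally closed subvarieties $S$ with the following property. There are an open set $\mathcal U\supset S$ in $\cY$, regular functions $t_1,\dots,t_m$ on $\mathcal U$, and an integer $c\le m$, such that
\begin{enumerate}[(i)]
\item $(\zeta,t_1,\dots,t_m)$ is \'etale, and $t_1,\dots,t_c$ vanish on $S$;
\item at every point of $S$, the form $\beta$ has rank at most $m-2s$ on the relative tangent vectors killed by $dt_1,\dots,dt_c$.
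\end{enumerate}
\end{lemma}

\begin{proof}
By generic smoothness and Noetherian induction, we may divide $\mu^{-1}(H)$ into finitely many pieces $S$, each of which is smooth over a smooth subvariety of $Z_M$. After covering these by finitely many open sets, we may choose the $t_i$ as in (i) so that $dt_1,\dots,dt_c$ cut out the tangent spaces of the fibers $S_z$.

The elements of $\mu(S_z)$ have semisimple part conjugate to $z$, and so lie in finitely many $H$-classes. Each component of $S_z$ therefore has a dense open subset that maps into one $H$-class, and this class has dimension at most $m-2s$. Lemma \ref{rank} gives (ii) on a dense subset of $S_z$, and semicontinuity gives it everywhere.
\end{proof}

Only finitely many pairs $(M,\theta)$ arise. After enlarging $p_0$, we may spread out Lemma \ref{strata} over a fixed number ring, so that it holds in every residue characteristic greater than $p_0$. To prove the first bound of Proposition \ref{local}, we use instead a finite cover of $\cY$ by \'etale charts over $\Z$, with $H=\cG$ and $c=s=0$. The argument is then the same for both bounds.

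\begin{proof}[Proof of Proposition \ref{local}]
Enlarge the field $E$ of Section \ref{parahoric}, keeping its degree bounded, so that the charts are defined over $\cO_E$ and $\cC$ contains a point $z\in Z_M(\cO_E)$. Let $\mathfrak m$ be the maximal ideal of $\cO_E$.

By properness, each $g\in\cC(F_v)\cap K_v$ lifts to a point $y\in\cY_z(\cO_E)$. Its reduction lies in $\mu^{-1}(H)$, and hence in one of the sets $S$. It suffices to bound the measure of the set $\cC_S$ of those $g$ whose lift reduces into a given $S$.

On $\cC_S$, the map $t=(t_1,\dots,t_m)$ takes values in $I=\mathfrak m^{\oplus c}\oplus\cO_E^{\oplus(m-c)}$. Choose an $\cO_v$-basis of $I$, and let $\tau_1,\dots,\tau_{m[E:F_v]}$ be the coordinates of $t$ in this basis. These are $F_v$-analytic functions on $\cC_S$, with values in $\cO_v$. Their differentials span the cotangent space.

At a point $g$, choose $m$ of them whose Jacobian has the largest absolute value, and call them $\tau_J$. Let $v_1,\dots,v_m\in T_g\cC(F_v)$ be the basis dual to $d\tau_J$. Cramer's rule shows that $dt(v_i)\in I$. The $v_i$ are therefore integral tangent vectors to $\cY_z$ at $y$, and their reductions are killed by $dt_1,\dots,dt_c$.

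It follows that the matrix $\beta(v_i,v_{i'})$ has entries in $\cO_E$, and has rank at most $m-2s$ modulo $\mathfrak m$. Its entries also lie in $F_v$, because $\beta$ and the $v_i$ are $F_v$-rational. Its determinant therefore has absolute value at most $q_v^{-2s}$. In other words,
\[
\ell_v\le q_v^{-s}\,|d\tau_J|\quad\text{at }g .
\]

There are boundedly many choices of $J$. In $F_v$-coordinates on $\cG(E)$, the set $\cC(F_v)$ is defined by equations of bounded degree in boundedly many variables, and the $\tau_i$ are rational functions of bounded degree. By B\'ezout's theorem, each fiber of $\tau_J$ contains boundedly many points at which $d\tau_J$ is invertible. As $\tau_J$ takes values in $\cO_v^m$, the integral of $|d\tau_J|$ over $\cC_S$ is bounded. This completes the proof.
\end{proof}

\subsection{The infinite places}

\begin{lemma}\label{noncompact}
The integral of $|f|$ over the points of $\cC$ at the noncompact places, with respect to $\prod\ell_v$, is $\lle1$.
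\end{lemma}

\begin{proof}
This is a sum of boundedly many orbital integrals, each normalized by $|D|^{1/2}$. We use two theorems of Harish-Chandra; see \cite{HC} and \cite[Part II, \S12]{Va}. First, on each Cartan subgroup, any fixed derivative of the normalized regular orbital integral of a function is bounded on the regular set by a Schwartz seminorm of that function. Second, by the limit formula, the normalized orbital integral at a singular semisimple element is a limit of such derivatives on a fundamental Cartan subgroup of its centralizer. The differential operator and the constant in this formula depend only on the centralizer, and there are finitely many centralizers up to conjugacy.

All normalized semisimple orbital integrals are therefore bounded by one Schwartz seminorm. By convolving $\Xi\cdot1_{\Omega a\Omega a^{-1}\Omega}$ on both sides with a fixed bump function, we obtain a smooth majorant of $|f|$ for which this seminorm is $\ll(1+\log Q)^C$.
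\end{proof}

\begin{lemma}\label{compact}
If $v$ is a compact place, then $|\chi_{\xi_v}(\cC)|\,\ell_v(\cC(F_v))\le C(\dim\xi_v)^{1-\kappa}$.
\end{lemma}

\begin{proof}
We have $\ell_v(\cC(F_v))\ll|D(\cC)|_v^{1/2}$. Let $\Phi$ be the root system, and let $\lambda$ be the dominant infinitesimal character of $\xi_v$. The Weyl character formula at a singular element gives
\[
|D(\cC)|_v^{1/2}|\chi_{\xi_v}(\cC)|\ll\max_w\prod_{\alpha\in w\Phi_M,\ \alpha>0}\langle\lambda,\alpha^\vee\rangle ,
\]
where $w$ runs over the Weyl group. The same product over all positive roots is $\asymp\dim\xi_v$.

For $x\ge1$, let $\Psi_x$ be the Levi subsystem generated by the simple roots with $\langle\lambda,\alpha^\vee\rangle\le x$. For every $\alpha>0$ we have
\[
\log\langle\lambda,\alpha^\vee\rangle=\int_1^\infty1_{\alpha\notin\Psi_x}\,\frac{dx}x+O(1).
\]
It therefore suffices to show that $|w\Phi_M\setminus\Psi_x|\le(1-\kappa)|\Phi\setminus\Psi_x|$.

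Choose an inner $\theta$ whose fixed group contains $T$ and has root system $\Psi_x$. Taking $g$ to be a general element of $wZ_Mw^{-1}$ in the definition of $s$ gives $2s(M,\theta)\le|\Phi\setminus(\Psi_x\cup w\Phi_M)|$. The required inequality now follows from Proposition \ref{dimineq}(a).
\end{proof}

\subsection{The global bound}

\begin{proof}[Proof of Proposition \ref{oneclass}]
We use Tamagawa measures. Strong approximation and the equality $\tau(G)=1$ give
\[
J_\cC(f)=|\chi_\xi(\cC)|\sum_{\gamma}\tau(G_\gamma)\int_{G_\gamma(\A)\backslash G(\A)}(|f|\otimes1_{G_c}\otimes1_K)(x^{-1}\gamma x)\,dx,
\]
where $\gamma$ runs over the $G(F)$-classes in $\cC(F)$. At most $|\ker^1(F,G_\gamma)|$ of these classes lie in the $G(\A)$-class of $\gamma$. By Sansuc's formula \cite{Sa} and the theorem that simply connected groups have Tamagawa number 1, we have $\tau(G_\gamma)|\ker^1(F,G_\gamma)|=|\operatorname{Pic}G_\gamma|$, which is bounded.

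The Galois module $X=X^*(G_\gamma)\otimes\Q$ depends only on $\cC$. It has no invariants, because $G$ is anisotropic. Lemmas \ref{noncompact} and \ref{compact} now give
\begin{equation}\label{euler}
J_\cC(f)\lle(\dim\xi)^{1-\kappa}\Delta_F^{-m/2}L(1,X)\prod_{v<\infty}L_v(1,X)^{-1}\ell_v(\cC(F_v)\cap K_v).
\end{equation}

Call $v$ \emph{good} if it is large, lies outside $R$, and does not divide $D(\cC)$. If $J_\cC(f)\ne0$, then $D(\cC)$ is a nonzero element of $\cO_F$ of norm at most $C^dQ^C$. The product of the $q_v$ over the places that are not good is thus at most $C^dQ^C$.

At a good place, $\cC(F_v)\cap K_v$ is a single $K_v$-class. If $\gamma$ lies in it, then $G_\gamma$ is unramified and meets $K_v$ in a hyperspecial subgroup \cite[Proposition 7.1]{Ko}. The formula for the order of a finite reductive group then shows that the factor at $v$ in (\ref{euler}) is $1+O(q_v^{-2})$. The product of these factors is at most $C^d$.

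The splitting field of $X$ has bounded degree over $F$ and is unramified at the good places, so its discriminant is at most $C^dQ^C$. Lemma \ref{Lvalue} gives $L(1,X)\lle1$. At the places that are not good, we apply Proposition \ref{local} and absorb the constants using (\ref{divisor}).
\end{proof}

\section{Summing over classes}\label{summing}

We now prove Proposition \ref{count}. All classes in this section are neat and have $J_\cC(f)\neq0$.

\subsection{Coordinates}

For each embedding $\sigma$ of $F$, the element $\log a$ determines a dominant real coweight $Y_\sigma$ of $\cG$, which is zero at the compact places. Put $\lambda_\sigma=Y_\sigma-w_0Y_\sigma$, where $w_0$ is the longest Weyl element. By (\ref{test}), the eigenvalues of $\sigma\cC$ in the representation of highest weight $\omega$ are $\ll_\omega e^{\langle\omega,\lambda_\sigma\rangle}$.

Write $\sum_\sigma\lambda_\sigma=(\lambda_1,\lambda_2,\dots)$ in the standard coordinates. In type $D$, we first replace the last coordinate of each $\lambda_\sigma$ by its absolute value. Let $u_l=\lambda_1+\dots+\lambda_l$. This is a concave sequence with $u_0=0$. In type $A$ it satisfies $u_l=u_{n-l}$, and in the other types it is nondecreasing. If $\Lambda=2\rho(\log a)$, then $Q\le e^\Lambda\ll Q$, and
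\[
\Lambda=\begin{cases}u_1+\dots+u_r&\text{in types $A$ and $C$},\\ u_1+\dots+u_{r-1}+u_r/2&\text{in type $B$},\\ u_1+\dots+u_{r-1}&\text{in type $D$}.\end{cases}
\]

Let $c_l$ be the trace on the $l$th exterior power of the standard representation. Let $\chi$ be the spin character in type $B$. In type $D$, let $\chi_\pm$ be the half-spin characters and put $\chi=\chi_++\chi_-$. We say that a function has \emph{cost} $u$ if its values on our classes lie in a box of size at most $C^de^u$.

If $G$ is an inner form, all of these functions take values in $\cO_F$. Then $c_l$ has cost $u_l$, and $\chi$ has cost $u_r/2$. The costs of $\chi_\pm$ add up to $u_{r-1}$, and each is at least $u_{r-2}/2$.

If $G$ is an outer form, the following changes occur. In type $A$, the values of $c_l$ and $c_{n-l}$ for $l<n/2$ are conjugate elements of $\cO_L$, with cost $2u_l$ over $L$. In type $D$, the values of $\chi_\pm$ are conjugate elements of $\cO_L$, with cost $u_{r-1}$ over $L$.

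\subsection{The case of regular classes}

A semisimple class is determined by $c_1,\dots,c_r$ in types $A$ and $C$, by $c_1,\dots,c_{r-1},\chi$ in type $B$, and by $c_1,\dots,c_{r-2},\chi_\pm$ in type $D$. In each case the costs add up to $\Lambda$. For an outer form there are $r-r_0$ conjugate pairs, and $\Delta_L=\Delta_F^2\mathfrak d$. The case $M=T$ of Proposition \ref{count} therefore follows once we know that the second bound of Lemma \ref{box} applies to each coordinate.

For the coordinates in $\cO_F$, note that $\Lambda\ge\frac12\dim\cG\cdot\log\Delta_F$. It suffices to show that each cost is at least $2\Lambda/\dim\cG$. Concavity gives $\Lambda\le u_1n^2/4$ in type $A$, and $\Lambda\le u_1r(r+1)/2$ otherwise. This deals with the $c_l$, since $u_l\ge u_1$. For the spin characters, we use $\Lambda\le(2r-1)u_r/2$ in type $B$, and $\Lambda\le3(r-1)u_{r-2}/2$ in type $D$.

For the coordinates in $\cO_L$, let $b_0$ be the least value of $b(\theta)$ for outer $\theta$. Then
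\[
\Lambda\ge\tfrac12\dim\cG\cdot\log\Delta_F+b_0\log\mathfrak d-O(d).
\]
In type $A$ we have $2u_l\ge8\Lambda/n^2$, and $b_0\ge n^2/8$ by (\ref{bouter}) below. In type $D$ we have $u_{r-1}\ge\Lambda/(r-1)$, and $b_0=r-1/2$. In both cases the cost is at least $\log\Delta_L-O(d)$, as required.

\subsection{The case of singular classes}

When $M\ne T$, we use only $k$ of the coordinates.

\begin{lemma}\label{finite}
Each of the following maps from $Z_M$ to $\C^k$ has finite fibers, of bounded cardinality.
\begin{enumerate}[(i)]
\item In type $A$: $(c_1,\dots,c_l,c_{n-1},\dots,c_{n-l'})$, where $l+l'=k$.
\item In types $B$, $C$, $D$: $(c_1,\dots,c_k)$.
\item In types $B$, $D$: $(c_1,\dots,c_{k-1},\chi)$.
\item In type $D$, if $m_0=0$ and $k\ge2$: $(c_1,\dots,c_{k-2},\chi_+,\chi_-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The fibers are affine varieties of bounded degree, so it suffices to show that they are compact. Suppose that a sequence of tuples $(y_i)$ is unbounded, while the sums $\sum m_iy_i^e$ for $1\le e\le l$ stay bounded. Rescale and pass to a nonzero limit. As the $m_i$ are positive, the Vandermonde determinant shows that the limit has at least $l+1$ nonzero entries. Thus, along a subsequence, at least $l+1$ of the $y_i$ tend to infinity.

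In case (i), apply this to the eigenvalues $x_1,\dots,x_{k+1}$ on the blocks, and to their inverses. The determinant is 1, so along a divergent sequence some eigenvalues tend to infinity and some to zero. There are at least $l+1$ of the first kind and $l'+1$ of the second, which is impossible.

In the other cases, take $y_i=x_i+x_i^{-1}$ for $1\le i\le k$, where $x_i$ is the eigenvalue on the block $GL(m_i)$. This gives (ii) at once. The function $\chi^2$ is a nonzero multiple of $\prod(y_i+2)^{m_i}$. If it stays bounded along a divergent sequence, some $y_i$ tends to $-2$ along a subsequence. This gives (iii). When $m_0=0$ we also have $(\chi_+-\chi_-)^2=\prod(y_i-2)^{m_i}$, so in (iv) another $y_i$ must tend to 2.
\end{proof}

By Lemma \ref{box}, if one of these maps has total cost $u$, there are at most $C^de^u$ classes of type $M$.

\subsubsection{Types $B$ and $C$}
Our formula for $\Lambda$ has $r$ terms. The sum of the $k$ smallest is the cost of (ii) or of (iii), and it is at most $k\Lambda/r$.

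\subsubsection{Type $D$}
Let $\bar u=\Lambda/(r-1)$. Concavity gives $\bar u\ge(u_1+u_{r-1})/2$. The sums $\sum_{i\le l}(\bar u-u_i)$ are concave in $l$, and are at least $u_{r-1}-\bar u$ for $l=1$ and $l=r-2$. Hence
\[
u_1+\dots+u_l\le(l+1)\bar u-u_{r-1}\qquad(1\le l\le r-2).
\]
We also have $u_{r-1}-\bar u\ge(r-2)\lambda_r/2\ge u_r-u_{r-1}$.

If $k\ge2$, it follows that (iii) has cost at most $(k-\frac12)\bar u\le2k\Lambda/(2r-1)$. If $k\ge3$ and $m_0=0$, then (iv) has cost at most $(k-1)\bar u\le k\Lambda/r$.

If $k=2$ and $m_0=0$, one of (ii) and (iv) has cost $x=\min(u_1+u_2,u_{r-1})$. We have $\Lambda\ge(u_1+u_2)+(r-4)u_2+u_{r-1}\ge rx/2$, as required.

If $k=1$, one of (ii) and (iii) has cost $x=\min(u_1,u_r/2)$. Here $u_{r-1}\ge(u_1+2u_r)/3\ge5x/3$. Therefore $\bar u\ge4x/3$, and $x\le\Lambda/r$.

\subsubsection{Type $A$, with $k\ge2$}
Use (i) with $l=\lceil k/2\rceil$. The corresponding $u_i$ are the $k$ smallest, so their sum is at most $k\Lambda/r$. This settles the case of inner forms.

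For an outer form, we count each of the first $\lfloor k/2\rfloor$ conjugate pairs using the second bound of Lemma \ref{box}. This saves a factor $\mathfrak d^{\varsigma}$ in total, and finishes the proof if $k$ is even.

If $k$ is odd, fix these pairs. By Lemma \ref{finite}, the pair $(c_l+c_{n-l},c_l-c_{n-l})$ then lies on a plane curve of bounded degree. Each $\lambda_\sigma$ is invariant under $-w_0$, so Lemma \ref{box} shows that each of the two entries takes at most $C^de^{u_l}$ values. The curve therefore contains at most $C^de^{u_l}$ such pairs, as required.

\subsubsection{Type $A$, with $k=1$}
The connected center of the centralizer of $\gamma\in\cC(F)$ is a one dimensional $F$-torus. Let $w$ be the value at $\gamma$ of a generator of its character group. Then $w+w^{-1}\in\cO_F$, and this number determines $\cC$ up to two choices.

A generator of the cocharacter group of $Z_M$ pairs with the half sum of the positive roots of $\cG$ to give $\pm nm_1m_2/(2\gcd(m_1,m_2))$. This is at least $1/\kappa$ in absolute value. Applying the eigenvalue bound to the representation whose highest weight is this half sum, we see that $w+w^{-1}$ has cost $\kappa\Lambda$. This completes the proof of Proposition \ref{count}.

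\section{The dimension inequality}\label{ineq}

It remains to prove Proposition \ref{dimineq}. We work over $\C$.

For (b), let $N_M$ be the number of positive roots of $M$. In type $A$ we have $N_M\le j(j+1)/2$, so $\dim\cG/M\ge k(r+j+1)\ge k(r+2)$. In types $B$ and $C$ we have $N_M\le j^2$, so $\dim\cG/M\ge2k(r+1)$. In type $D$ with $j\ge2$ we have $N_M\le j(j-1)+1$, so $\dim\cG/M\ge2kr$. In type $D$ with $j=1$ we have $m_0=0$, and $\dim\cG/M=2r^2-2r-2\ge(r-1)(2r-1)$. In each case this is at least $\kappa\dim\cG$.

For (a), we may assume that $\theta\ne1$. Write $b=b(\theta)$, choose $g\in H\cap\mu(\cY)$ with $\dim g^H$ maximal, and put
\[
\delta=\tfrac12(\dim M-\dim H_g),
\]
where $H_g$ is the centralizer of $g$ in $H$. Then $s(M,\theta)=b-\delta$. The rank of $H$ is $r$ if $\theta$ is inner and $r_0$ if it is outer, and we have
\begin{equation}\label{crude}
\delta\le N_M+\tfrac12(r-\operatorname{rank}H).
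\end{equation}
This proves (a) for $M=T$. From now on $M\ne T$, so that $j\ge1$.

\subsection{Flags and tables}

We attach to $\theta$ a semisimple operator $t$ on the standard representation. In the outer case of type $A$, $\theta$ is the adjoint inverse for a bilinear form, and $t$ is the operator that relates this form to its transpose. In all other cases $\theta=\Ad t$, with $t$ in the general linear, symplectic or orthogonal group. In every case $t$ commutes with $g$.

Let $V_y$ be the $y$-eigenspace of $t$, let $n_y=\dim V_y$, and let $\mathbf V$ be the multiset of eigenvalues. We call $y$ \emph{special} if $y=\pm1$.

The element $g$ preserves a flag on whose graded pieces it acts by scalars. In type $A$, the pieces have dimensions $m_i$. In the other types there is a piece of dimension $m_0$ with scalar 1, and for each $i\geq 1$ there are two pieces of dimension $m_i$, with scalars $x_i^{\pm1}$.

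The flags with these properties, isotropic or not, form a projective variety. The torus that acts by a scalar on each $V_y$ preserves this variety, and so has a fixed point. We may therefore take the flag to be $t$-stable. We call the multiset of eigenvalues of $t$ on a graded piece a \emph{row}, and the multiplicities in a row its \emph{entries}. The rows partition $\mathbf V$.

Put $(\iota,\eta)=(0,1)$, $(1,0)$ and $(-1,1)$ in the linear, symplectic and orthogonal cases respectively. Let $A\subset\mathbf V$ be a multiset of size $a$, with multiplicities $a_y$, and with $a'$ elements that are not special. We define
\[
\se(A)=a^2-\sum_ya_y^2,\qquad\sff(A)=\se(A)+\iota a' .
\]

\begin{lemma}\label{mono}
If $A$ is nonempty, then $\sff(A)\le(a-\eta)\,\sff(\mathbf V)/(n-\eta)$.
\end{lemma}

\begin{proof}
This is clear if $a=\eta$. Otherwise, it suffices to show that $\sff(A)/(a-\eta)$ does not decrease when an element $y$ is added to $A$. Let $c=a-a_y$. The increase in $\sff$ is $2c$ if $y$ is special, and $2c+\iota$ if it is not. We have $\se(A)\le2c(a-1)-c(c-1)$. We also have $a'\le c$ if $y$ is special, and $a-c\le a'\le a$ if it is not. In each case, these inequalities show that $\sff(A)$ is at most $a-\eta$ times the increase.
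\end{proof}

For a partition $w_1\ge w_2\ge\cdots$, let $\operatorname{alt}(w)=w_1-w_2+w_3-\cdots$. Let $w$ be the transpose of the Jordan type of a unipotent element. Its centralizer in the general linear group has dimension $\sum w_i^2$. In a symplectic or orthogonal group, the dimension is $\frac12(\sum w_i^2\pm\operatorname{alt}(w))$, with the plus sign in the symplectic case \cite[\S6.1]{CM}. These expressions are nondecreasing in the dominance order. Indeed, moving a box to an earlier part raises $\sum w_i^2$ by at least 2, and changes $\operatorname{alt}(w)$ by at most 2.

Let $w(x,y)$ be the partition formed by the entries at $y$ of the rows with scalar $x$. It is dominated by the transposed Jordan type of $g$ on its generalized $x$-eigenspace in $V_y$. We may therefore use the $w(x,y)$ to bound $\dim H_g$ from below.

\subsection{The case of type $A$}

Summing Lemma \ref{mono} over the $k+1$ rows gives
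\begin{equation}\label{rows}
\sum_{\text{rows}}\se(A)\le\frac jr\,\se(\mathbf V).
\end{equation}
If $\theta$ is inner, then $2b=\se(\mathbf V)$ and $2\delta\le\sum\se(A)$. Thus $s(M,\theta)\ge kb/r$, as required.

If $\theta$ is outer, then $H$ is the product of $SO(V_1)$, $Sp(V_{-1})$, and a group $GL(V_y)$ for each pair $\{y,y^{-1}\}$ that is not special. Therefore
\begin{equation}\label{bouter}
4b=\se(\mathbf V)+n^2-2+n_1-n_{-1}.
\end{equation}
This is at least $n^2-n-2$. If $n$ is odd, then $n_1\ge1$ and $\se(\mathbf V)\ge2(n-n_1)$, so that $4b\ge(n-1)(n+2)$.

Suppose first that $k\ge2$. We must show that $4\delta\le4bj/r+2\lfloor k/2\rfloor$. The centralizer formulas, together with $\sum m_i^2\le n+j(j+1)$, give
\[
4\delta\le\sum_{\text{rows}}\se(A)+n+j(j+1)-2+n_1 .
\]
By (\ref{rows}), (\ref{bouter}) and the inequality $n_{-1}\le n-n_1$, it suffices to prove that
\[
(j-1)(k-1)+2\lfloor k/2\rfloor\ge\frac{2j+n_1(k-j)}r .
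\]
If $k\le j$, the right hand side is less than 2, and the inequality holds. If $k>j$, the right hand side is at most $k-j+1$, and the inequality holds unless $j=1$ and $k$ is odd. In that case $n$ is odd, and (\ref{crude}) gives $4\delta\le n+3\le4b/r+2$, which suffices.

Now suppose that $k=1$. The number $s=s(M,\theta)$ is a nonnegative integer, and we claim that it is nonzero. Otherwise $\dim g^H=\dim g^{\cG}=\dim\cG/M>0$. Then $g$ acts trivially on the $\theta$-stable complement of $\operatorname{Lie}H$. This complement generates $\g$, so $g$ is central, which is a contradiction.

We have $N_M\le1/\kappa-n/2$, and so (\ref{crude}) gives $\delta\le1/\kappa-(n+1)/4\le1/\kappa-1$. Hence $b=s+\delta\le s/\kappa$, as required.

\subsection{The case of types $B$, $C$ and $D$}

Here $4b=\sff(\mathbf V)$. Put $\varrho=4b/(n-\eta)$. The group $H$ is isogenous to a product of general linear groups and the two classical groups on $V_{\pm1}$. From this description we read off the following bounds.
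\begin{itemize}
\item In the orthogonal case, $2b\ge n-1$.
\item In type $C$, and for inner $\theta$ in type $D$, we have $2b\ge2(n-2)$.
\item For outer $\theta$ in type $D$, we have $2b\ge3(n-3)$ unless $\pm t$ is a reflection.
\end{itemize}
In particular, $\varrho\ge2$. The centralizer formulas give
\begin{equation}\label{deltaalt}
4\delta\le\sum_{\text{rows}}\se(A)+\iota\Big(m_0-\sum_{x,y=\pm1}\operatorname{alt}w(x,y)\Big).
\end{equation}

We divide the right hand side among the blocks of $M$. Let $A_0$ be the row of size $m_0$ if $m_0\ge2$, and let it be empty otherwise. For $i\ge1$, let $w_{iy}$ and $w'_{iy}$ be the entries of the two rows of size $m_i$, and let $A_i$ be the union of these rows. Put $\psi_{iy}=0$ if $\{w_{iy},w'_{iy}\}=\{0,1\}$, and $\psi_{iy}=\lceil|w_{iy}-w'_{iy}|/2\rceil$ otherwise. Define
\[
\delta_i=2m_i^2-\sum_y(w_{iy}^2+w_{iy}'^{\,2})+2\sum_{y=\pm1}\psi_{iy} .
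\]
Let $X\in\{0,1,2\}$ be the number of special $y$ whose multiplicities in $A_0$ and in $\mathbf V$ have different parity.

\begin{lemma}\label{split}
If $m_0\ne1$, then $4\delta\le\sff(A_0)+X+\sum_i\delta_i$. If $m_0=1$, then $4\delta\le\sum_i\delta_i$.
\end{lemma}

\begin{proof}
Fix $x,y=\pm1$. Let $a$ be the multiplicity of $y$ in $A_0$ if $x=1$, and let $a=0$ if $x=-1$. The function $\operatorname{alt}$ changes by at most 1 when a part changes by 1, and it is unchanged when two equal parts are deleted.

Equalize and delete all the pairs $(w_{iy},w'_{iy})$ in $w(x,y)$, apart from those equal to $\{0,1\}$. This leaves $a$ and some parts equal to 1, whose alternating sum is within 1 of $a$. Thus
\[
|\operatorname{alt}w(x,y)-a|\le1+2\sum_{i:\,x_i=x}\psi_{iy} ,
\]
and the term 1 may be dropped if the left hand side is even.

Now $\operatorname{alt}w(x,y)$ has the same parity as the dimension of the generalized $x$-eigenspace of $g$ in $V_y$. As $H$ is connected, this dimension is even for $x=-1$, and has the parity of $n_y$ for $x=1$. The term 1 is therefore needed at most $X$ times, and the lemma follows from (\ref{deltaalt}). When $m_0=1$ we have $X=1$, and this cancels the term $\iota m_0$.
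\end{proof}

\begin{lemma}\label{rowzero}
If $m_0\ge2$, then $\sff(A_0)+X\le(m_0-\eta)\varrho$.
\end{lemma}

\begin{proof}
If $X=0$, this is Lemma \ref{mono}. Otherwise, as $n-m_0$ is even, the complement of $A_0$ in $\mathbf V$ contains two distinct elements $y,y'$, exactly $X$ of which are special. Put $a=m_0$, and let $a''$ be the number of elements of $A_0$ different from both $y$ and $y'$.

Adding $y$ and $y'$ to $A_0$ raises $\sff$ by at least $X+2(a+a'')$. By Lemma \ref{mono} for the enlarged multiset, it suffices to show that
\[
\sff(A_0)+X\le(a-\eta)(a+a'').
\]

In the orthogonal case we have $a\ge3$. If $a''\ge1$, the inequality follows from $\sff(A_0)\le a^2-a$. If $a''=0$, then $A_0$ has at most two distinct elements, and $\sff(A_0)\le a^2-\lceil a^2/2\rceil\le a^2-a-2$.

In the symplectic case, $X$ of the special multiplicities of $A_0$ are odd. This gives $\sff(A_0)\le a^2-X$, which suffices.
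\end{proof}

\begin{lemma}\label{rowi}
For $i\ge1$ we have
\begin{equation}\label{deltai}
\delta_i\le2m_i(m_i-1)\qquad\text{and}\qquad\delta_i\le\tfrac12\sff(A_i)+m_i .
\end{equation}
Consequently, $\delta_i\le(2m_i-2)\varrho$.
\end{lemma}

\begin{proof}
Let $u=w_{iy}+w'_{iy}$. The net amount subtracted at $y$ in the definition of $\delta_i$ is always at least $u$, and at least $(u^2-u)/2$. It is at least $u^2/2$ if $u$ is even or $y$ is not special. Summing over $y$ gives (\ref{deltai}).

If $m_i\le2$, the last claim follows from the first bound in (\ref{deltai}). The second bound and Lemma \ref{mono} give $\delta_i\le(m_i-\eta/2)\varrho+m_i$. As $\varrho\ge2$, this suffices for $m_i\ge3$ in the orthogonal case, and for $m_i\ge4$ in the symplectic case.

Finally, suppose that $m_i=3$ in the symplectic case. If $n\ge8$, then $\varrho\ge3$ and the first bound suffices. If $n=6$, then $A_i=\mathbf V$ has even special multiplicities, and so $\delta_i\le\se(\mathbf V)/2\le3\varrho$.
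\end{proof}

Except in type $D$ with $m_0=0$, these three lemmas give $4\delta\le(n-2k-\eta)\varrho$. (In type $C$ with $m_0=0$, note that $X=0$.) Therefore $s(M,\theta)\ge2kb/(n-\eta)=\kappa b$.

It remains to treat type $D$ with $m_0=0$. Put $\varrho'=4b/n$. We must show that $4\delta\le2j\varrho'$, where $j=\sum(m_i-1)$. Lemma \ref{mono} gives $\sff(A_i)\le2m_i\varrho'$, and so (\ref{deltai}) gives
\[
\delta_i\le\min\big(2m_i(m_i-1),\ m_i\varrho'+m_i\big).
\]

If $\theta$ is inner, then $X=0$ and $\varrho'\ge3$. We obtain $\delta_i\le(2m_i-2)\varrho'$ for all $i$, and Lemma \ref{split} gives the result.

If $\theta$ is outer and $\pm t$ is not a reflection, then $X=2$ and $\varrho'\ge15/4$. We obtain $\delta_i+2\le(2m_i-2)\varrho'$ whenever $m_i\ge2$, and $\delta_i\le0$ otherwise. As some $m_i$ is at least 2, Lemma \ref{split} again gives the result.

Finally, suppose that $t$ is a reflection. The line $V_{-1}$ contributes to a single row, of size $m_i$ say, and $g$ acts trivially on it. In (\ref{deltaalt}), the sum of the $\se(A)$ is $2(m_i-1)$, and the alternating sums add up to at most 2. Hence $4\delta\le2j+2$. On the other hand, $2j\varrho'=4j(n-1)/n\ge7j/2$, which settles the case $j\ge2$. If $j=1$, we observe that $\dim M\equiv r$ and $\dim H_g\equiv r-1$ modulo 2. Then $4\delta\equiv2$ modulo 4, and so $4\delta\le2$. This completes the proof of Proposition \ref{dimineq}, and with it the proof of Theorem \ref{main}.

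\end{document}
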